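# Bounds in the polynomial Szemerédi theorem, and characteristic factors for polynomial averages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an iterated-logarithm bound in the polynomial Szemerédi theorem in the integers, for every family of one-variable integer polynomials for which that theorem holds. We also determine the smallest characteristic Host–Kra–Ziegler factor of every such polynomial progression. For $k+1\ge3$ terms its step is at most $k-1$, as was conjectured. Contrary to a second conjecture, it is not determined by Weyl systems.

## 1. Introduction

Host and Kra [HK1] and Ziegler [Z] showed that ergodic averages along arithmetic progressions of length $k+1$ are governed by a $(k-1)$-step pro-nilfactor $Z_{k-1}$. Averages along a polynomial progression
$$x+P_0(n),\ x+P_1(n),\ \dots,\ x+P_k(n)\qquad(P_0=0,\ k\ge1)\tag{1}$$
are also governed by some $Z_s$ [HK2, Le2]. However, the distribution of (1) on nilmanifolds has been described explicitly only in special cases [Le3, Ku]. We solve two problems that depend on this distribution.

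### 1.1. Bounds

Integer polynomials are *jointly intersective* if they have a common root modulo every positive integer. Polynomials vanishing at $0$ are the main example. For those, Bergelson and Leibman [BL] proved that every set of positive density contains (1). Bergelson, Leibman and Lesigne [BLL2] showed that joint intersectivity is necessary and sufficient. These proofs give no bounds, and Gowers [Go2] posed the problem of finding them.

Bounds are known for several special families:

- linear patterns [Go1, LSS2, O1] and two-point patterns [Lu, O2];
- $P_j=c_jn^d$ [Pr];
- polynomials of distinct degrees vanishing at $0$ [PP, Pe, SW];
- three-term progressions with difference $n^2-1$ [PSS];
- $P_j=c_jP$ with $P(0)=0$ [AS].

See also the recent paper [BGS]. Over prime fields, Altman and Sawhney [AS] treat all "transferable" patterns, a class that excludes $x,x+n,x+2n,x+n^2$. To my knowledge, no bound was known for a general family.

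Write $[N]=\{1,\dots,N\}$, and let $\log_5$ be the five-fold iterated logarithm.

**Theorem A.** *Let $P_0=0,P_1,\dots,P_k\in\mathbb Z[n]$ be distinct and jointly intersective. There are $c,C>0$ such that if $N\ge C$, $A\subseteq[N]$ and*
$$|A|\ge CN\exp\big(-c(\log_5N)^c\big),$$
*then $A$ contains $k+1$ distinct integers of the form (1), with $n\ge1$.*

I have not tried to minimise the number of logarithms. The multidimensional Bergelson–Leibman theorem is not treated.

### 1.2. Characteristic factors

Let $P_0=0,P_1,\dots,P_k\in\mathbb Z[n]$ have nonconstant differences. Constant terms are irrelevant here, so assume $P_j(0)=0$. The factor $Z_s$ of an ergodic system is *characteristic at $i$* if, for bounded functions $f_j$,
$$\mathbb E(f_i\mid Z_s)=0\quad\Longrightarrow\quad\lim_{N\to\infty}\mathbb E_{n\in[N]}\int\prod_{j=0}^kT^{P_j(n)}f_j\,d\mu=0 .$$
The least such $s$ for totally ergodic systems is the *Host–Kra complexity*. It was conjectured to be at most $k-1$, and to equal the corresponding quantity for Weyl systems; see [BLL1, Le3] and [Ku, §1]. Both statements were known for $k\le3$ [Fr] and for homogeneous progressions [Ku].

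An *$r$-fold relation* is a tuple $Q_0,\dots,Q_k\in\mathbb R[y_1,\dots,y_r]$ with
$$\sum_{j=0}^kQ_j\big(x_1+P_j(n_1),\dots,x_r+P_j(n_r)\big)=0 .$$
Let $s_i$ be the supremum of the total degree of $Q_i$ over all $r$ and all $r$-fold relations. Allowing only $r=1$ gives the Weyl complexity [Ku].

**Theorem B.**

1. *One has $s_i\le k-1$.*
2. *The factor $Z_{\max(s_i,1)}$ is characteristic at $i$ in every ergodic system.*
3. *If $s_i\ge1$, then $Z_{s_i-1}$ fails to be characteristic at $i$ in some totally ergodic system.*
4. *Some progression has Weyl complexity at most $3$ at every index, but has $s_0\ge4$.*

Thus for $k\ge2$, Ziegler's $k$-universal characteristic factor is characteristic for all polynomial averages of length $k$.

### 1.3. Method

Put $u_j=x+P_j(n)$. Comparison with a linear pattern in $\mathbb Z$, as in [PSS, AS], is obstructed by identities such as
$$x^2+2x-2(x+n)^2+(x+2n)^2-2(x+n^2)=0 .$$
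We read these identities as *linear* equations between the vectors $(u_j,u_j^2,\dots,u_j^D)$. They define a linear pattern in a lattice of fixed dimension. This pattern is invariant under translations and dilations, so a density increment applies to it (§3).

The key step (§4) shows that the polynomial count on a generic nilsequence is an average of counts of this one pattern. This gives a lower bound that does not depend on the nilmanifold. An energy increment reduces Theorem A to generic nilsequences (§§5–6). The use of Lie algebras of polynomials was influenced by Leibman [Le3] and Altman [Al].

Theorem B is proved in §§7–8.

## 2. Tools

In §§2–6 the polynomials of Theorem A are fixed, and $d$ is their largest degree. All constants may depend on them and may change from line to line. For $t\ge2$, $\operatorname{qp}(t)$ denotes a quantity $\exp(C(\log t)^C)$. When $m\ge2$ is a bound on dimensions, $E$ denotes a quantity $\exp(m^C)$. Always $K\ge2$.

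The $P_j$ have a common complex root. Otherwise some $\mathbb Z[n]$-combination of them would be a nonzero integer, contradicting intersectivity. In particular their differences are nonconstant.

### 2.1. Nilmanifolds

We follow [GT, Len]. A nilmanifold $G/\Gamma$ of degree $s$ has $G$ connected and simply connected, a filtration $\mathfrak g=\mathfrak g_0=\mathfrak g_1\supseteq\dots\supseteq\mathfrak g_{s+1}=0$, and an adapted Mal'cev basis $X_1,X_2,\dots\in\log\Gamma$. Its *complexity* is the largest height of the structure constants. The basis defines a right-invariant metric $d_G$. A rational subspace has *height* at most $K$ if it has a basis whose coordinates have height at most $K$. All degrees below are $O(1)$.

Polynomial sequences are the maps $e^{\xi(y)}$ with $\xi$ in
$$\operatorname{poly}(\mathfrak g)=\bigoplus_{a=0}^s\mathfrak g_ay^a ,$$
and similarly in several variables. This space is a nilpotent Lie algebra under the pointwise bracket. A real nilsequence $F(e^{\xi(y)}\Gamma)$ has *size* $(m,K)$ if $\dim G\le m$ and both the complexity and $\|F\|_{\rm Lip}$ are at most $K$.

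A *character* of a Lie algebra is a linear functional $\chi$ vanishing on brackets. It satisfies $\chi(\log(e^Xe^Y))=\chi(X)+\chi(Y)$. A character of $\mathfrak g$ is *horizontal* if it is integral on $\log\Gamma$.

Suppose that $\dim G\le m$ and the complexity is at most $K$. We use the following standard facts from [GT, Appendix A]. The dependence on $m$ is in [TT, Appendix A] and [Len, Appendix B].

- A subalgebra of height at most $K$, with the induced filtration, has an adapted Mal'cev basis of height at most $K^E$. Its nilmanifold has complexity at most $K^E$.
- Restricting to such a subnilmanifold, or lifting to a product of $O(1)$ nilmanifolds, multiplies Lipschitz norms by at most $K^E$.
- If $X$ has coordinates of size at most $t\le1$, then $d_G(e^X,1)\le K^Et$. Left translation by $e^X$ multiplies Lipschitz norms by at most $K^E$.
- There is a positive integer $Q\le K^E$ such that $e^{QX}\in\Gamma$ whenever $X$ has integer coordinates.

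**Theorem 2.1** (Leng–Sah–Sawhney [LSS1]). *Let $f:[L]\to[-1,1]$ satisfy $\|f\|_{U^{s+1}[L]}\ge\tau$, where $0<\tau<1/2$. Then $\mathbb E_{[L]}f\phi\ge1/\operatorname{qp}(1/\tau)$ for some $[-1,1]$-valued nilsequence $\phi$ of degree $s$ and size $(C(\log1/\tau)^C,\operatorname{qp}(1/\tau))$.*

**Theorem 2.2** (Leibman [Le1]). *A polynomial sequence $e^{\xi(\mathbf n)}\Gamma$, $\mathbf n\in\mathbb Z^b$, is equidistributed along every Følner sequence if, for every nonzero horizontal character $\eta$, the polynomial $\eta\circ\xi$ has an irrational nonconstant coefficient.*

**Theorem 2.3** (Green–Tao [GT, Theorem 2.9], with the bounds of Tao–Teräväinen [TT, Appendix A]). *Suppose that $M\ge K^E$ and that a nilsequence of size $(m,K)$ satisfies*
$$\Big|\mathbb E_{n\in[M]}F(e^{\xi(n)}\Gamma)-\int F\Big|>1/K .$$
*Then there is a nonzero horizontal character $\eta$, with coordinates at most $K^E$, such that every nonconstant coefficient of $\eta\circ\xi$ is within $K^E/M$ of an integer.*

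The references use the binomial basis for polynomials. Multiplying $\eta$ by $s!$ gives the form above.

### 2.2. Local Gowers norm control

The next lemma is Bergelson's PET induction [Be] with short shifts. It matters that the lower bound in the conclusion does not involve $K$.

**Lemma 2.4.** *There is $D=D(k,d)\ge1$ with the following property. Let $p_0,\dots,p_k\in\mathbb Z[n]$ have degree at most $d$, coefficients of size at most $K$, and nonconstant differences. Let each $f_j:\mathbb Z\to[-1,1]$ be supported on an interval of length $L$. Suppose that $0<\varepsilon<1/2$, $M\ge(K/\varepsilon)^C$ and*
$$\Big|\frac1L\sum_{x\in\mathbb Z}\mathbb E_{n\in[M]}\prod_jf_j(x+p_j(n))\Big|\ge\varepsilon.\tag{2}$$
*Then for each $i$ there are positive integers $Q\le(K/\varepsilon)^C$ and $L'\asymp M^{1/2}$ with*
$$\frac1L\sum_{x\in\mathbb Z}\|f_i(x+Q\,\cdot)\|_{U^{D+1}[L']}\ge\varepsilon^C .$$

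*Proof.* Let $e$ be the largest degree of a difference, and suppose $e\ge2$. Choose a base index $o$ with $\deg(p_i-p_o)=e$, and translate $x$ so that $p_o=0$. The *weight* of the family is $(w_d,\dots,w_1)$, where $w_a$ counts the distinct leading coefficients in degree $a$.

Shifting $n$ by $h\in[H]$ changes (2) by $O(H/M)$. Take $H\asymp C\varepsilon^{-2}$, average over $h$, and remove $f_o$ by Cauchy–Schwarz. For a proportion $\gg\varepsilon^2$ of the pairs $h,h'\in[H]$, the family
$$p_j(n+h),\quad p_j(n+h')\qquad(j\ne o)$$
has an average of the form (2) of size $\gg\varepsilon^2$.

Outside $O(1)$ values of $h-h'$, the only constant differences in this family are between the two copies of a linear $p_j$. Fix such a pair $h,h'$, and merge those copies by multiplying the appropriately translated functions. The function $f_i$ attached to $p_i(n+h)$ is not merged, and we keep it as the distinguished function.

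Suppose some $j\ne o$ has $\deg(p_i-p_j)=e$. Choose such a $p_j$ of least degree. It has least degree among all $p_l$ with $l\ne o$, so taking $p_j(n+h)$ as the new base lowers the weight lexicographically. If there is no such $j$, all new differences have degree less than $e$, and the weight drops again.

The family at most doubles at each step. Hence after $O_{k,d}(1)$ steps all differences are linear. We reach an average of size at least $\varepsilon^C$ along polynomials $a_jn+b_j$, with distinct slopes $|a_j|\le(K/\varepsilon)^C$. Choose $D$ so that there are at most $D+2$ of them.

Put $Q=\prod_{j\ne i}|a_i-a_j|$ and $L_1=\lfloor M^{1/2}\rfloor$. For each $j\ne i$, shift $(x,n)$ by
$$\frac{Qh_j}{a_i-a_j}(-a_j,1),\qquad h_j\in[L_1].$$
This fixes the argument of $f_j$ and moves that of $f_i$ by $Qh_j$. The total error is $O(QL_1/M)$. Add further shifts $(Qh,0)$ until there are $D+1$ variables.

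For fixed $x,n$, the average over these variables has the form $\mathbb E_hg(\sum_jh_j)\prod_jB_j(h)$. Here $g=f_i(x+a_in+b_i+Q\,\cdot)$, and $B_j$ is $1$-bounded and independent of $h_j$. Absorb the interval cutoffs into the $B_j$ and apply Cauchy–Schwarz in each variable, in a cyclic group of order $\asymp L_1$. The average is $O(\|g\|_{U^{D+1}[L']})$, where $L'=(D+1)L_1$. Summing over $x$ finishes the proof. ∎

This value of $D$ is fixed until the end of §6.

## 3. Linear patterns in $\mathbb Z^R$

Fix $R=O(1)$. A *grid of side $L'$* is a set $z_0+Q[L']^R$ with $Q$ a positive integer. This section follows the density increment method of [Go1, LSS2].

**Lemma 3.1.** *Let $\phi$ be a nilsequence on $\mathbb Z^R$ of size $(m,K)$, and let $L\ge K^E$. The uniform measure on $[L]^R$ is within $m/K$, in total variation, of an average of uniform measures on grids in $[L]^R$. Each grid has side at least $L^{1/E}$, and on each of them $\phi$ is within $m/K$ of a constant.*

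*Proof.* First let $p$ be a real polynomial of degree $a=O(1)$. We claim that there is such a decomposition, with error $O(L^{-c})$ and sides $L'\gg L^c$, such that on each grid
$$p(z_0+Qz)=t+p_1(z)+p_2(z).\tag{3}$$
Here $t\in[0,1)$, $p_1$ has integer coefficients, $p_2=O(L^{-c})$ on $[L']^R$, and $p_1,p_2$ have degree at most $a$.

This is trivial for $a=0$. For $a\ge1$, Weyl's inequality gives $\min_{1\le Q\le X}\|Q^a\beta\|_{\mathbb R/\mathbb Z}\ll X^{-c}$, uniformly in $\beta$. Apply it successively to the $O(1)$ coefficients of degree $a$, with $X$ a rapidly decreasing power of $L$, and multiply the resulting integers. We get $Q\le L^{1/2}$ with $\|Q^a\beta\|_{\mathbb R/\mathbb Z}\ll L^{-c}$ for all these coefficients, where $c<1/2$.

On every grid of step $Q$ and side $\lfloor L^{c/2a}\rfloor$, the top-degree part is an integer polynomial plus $O(L^{-c/2})$. Average over all such grids in $[L]^R$, and apply induction to the lower-degree part. This proves the claim.

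Now write $\phi=F(e^\xi\Gamma)$. The $X_1$-coordinate $\eta$ is a character. Apply the claim to $p=\eta\circ\xi$. If $\deg p=a$, then $X_1\in\mathfrak g_a$, since the basis is adapted. So on each grid
$$e^{\xi(z_0+Qz)}=e^{p_2(z)X_1}e^{tX_1}e^{\xi'(z)}e^{p_1(z)X_1},$$
where $e^{\xi'}$ is a polynomial sequence in $\exp\ker\eta$. The last factor lies in $\Gamma$, and the first changes $F$ by at most $K^EL^{-c}\le1/K$.

We are left with the nilsequence $F(e^{tX_1}e^{\xi'}\Gamma)$, which has size $(m-1,K^E)$. Repeat at most $m$ times. The quantities $E^m$ and $c^{-m}$ are again of the form $E$. ∎

**Proposition 3.2.** *Fix $w$ and a subspace $\mathcal L\subseteq(\mathbb Q^R)^{k+1}$ that contains the diagonal and projects onto the product of any two factors. Constants may depend on $w$ and $\mathcal L$. Let $0<\alpha<1/2$ and $\log\log L\ge\operatorname{qp}(1/\alpha)$.*

*If $B\subseteq[L]^R$ has density at least $\alpha$, and $\Pi$ is a nonzero polynomial on $\mathcal L$ of degree at most $w$, then $\Pi(\mathbf z)\ne0$ for some $\mathbf z\in\mathcal L\cap B^{k+1}$.*

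*Proof.* Suppose not. For functions on $[L]^R$, put
$$\Lambda(f_0,\dots,f_k)=L^{-\dim\mathcal L}\sum_{\mathbf z\in\mathcal L\cap([L]^R)^{k+1}}\prod_jf_j(z_j).$$
Since $\mathcal L$ contains the diagonal, counting lattice points near the centre of the box gives $\Lambda(1,\dots,1)\gg1$. The Schwartz–Zippel lemma gives $\Lambda(1_B,\dots,1_B)=O(1/L)$.

Let $\beta$ be the density of $B$, and let $f=1_B-\beta1_{[L]^R}$. By telescoping, $|\Lambda|\gg\alpha^{k+1}$ with $f$ in some position $i$ and $1$-bounded functions elsewhere.

Choose a prime $p\asymp L$ so large that points of the box satisfying the equations of $\mathcal L$ modulo $p$ satisfy them exactly. For each $j\ne i$, fix a linear map $\sigma_j:\mathbb Q^R\to\mathcal L$ whose $i$th component is the identity and whose $j$th component is zero. Work modulo $p$, shift $\mathbf z$ by $\sum_j\sigma_j(h_j)$, and apply Cauchy–Schwarz in each $h_j\in\mathbb F_p^R$. This gives
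$$\|f\|_{U^{k+1}(\mathbb F_p^R)}\ge\|f\|_{U^k(\mathbb F_p^R)}\gg\alpha^{k+1}.$$

The map $z\mapsto\sum_\nu z_\nu(2L)^{\nu-1}$ is a Freiman isomorphism from $[L]^R$ onto a subset of $[(2L)^R]$, so it preserves parallelepipeds. Apply Theorem 2.1 to the image of $f$ and pull back. We obtain a $1$-bounded nilsequence $\phi$ on $\mathbb Z^R$ with $\mathbb E_{[L]^R}f\phi\ge\rho$. Both $1/\rho$ and its size parameters $m,K$ are at most $\operatorname{qp}(1/\alpha)$.

Enlarge $K$ so that $m/K\le\rho/100$, and apply Lemma 3.1. The resulting random grid $V$ satisfies
$$\mathbb E\,|\mathbb E_Vf|\ge\rho/2,\qquad \mathbb E\,\mathbb E_Vf\ge-\rho/4 .$$
Hence $B$ has density at least $\beta+\rho/8$ on some grid of side at least $L^{1/E}$.

The map $z\mapsto z_0+Qz$, applied to every factor, preserves $\mathcal L$. It pulls $\Pi$ back to a nonzero polynomial of the same degree. We may therefore rescale the grid and repeat, with the same $\rho,m,K$. There can be at most $8/\rho$ repetitions. If $\log\log L\ge\operatorname{qp}(1/\alpha)$, the side stays above $K^E$ for longer than that, which is a contradiction. ∎

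## 4. A lower bound independent of the nilmanifold

Recall that $u_j=x+P_j(n)$. For $\zeta\in\mathfrak g[y]$, put
$$\zeta^u=(\zeta(u_0),\dots,\zeta(u_k))\in\mathfrak g^{k+1}[x,n].$$
For a rational subspace $\mathfrak k\subseteq\mathfrak g[y]$, let $\mathfrak h(\mathfrak k,u)\subseteq\mathfrak g^{k+1}$ be the Lie algebra generated by the coefficients of all $\zeta^u$ with $\zeta\in\mathfrak k$. Equivalently, it is generated by their values. It is rational. Let $H=\exp\mathfrak h(\mathfrak k,u)$, and define, using Haar probability measure,
$$I(F;\mathfrak k,u)=\int_{H/(H\cap\Gamma^{k+1})}F\otimes\dots\otimes F .$$
Write $\Delta X=(X,\dots,X)$.

**Proposition 4.1.** *For $0<\alpha<1/2$ there is $\varepsilon(\alpha)\in(0,\alpha)$, with $\log\log(1/\varepsilon(\alpha))\le\operatorname{qp}(1/\alpha)$, that has the following property.*

*Let $G/\Gamma$ be any nilmanifold. Let $\mathfrak k$ be a rational space of $\mathfrak g$-valued polynomials of degree at most $D$ that contains all constants. If $F:G/\Gamma\to[0,1]$ is continuous and $\int F\ge\alpha$, then $I(F;\mathfrak k,u)\ge\varepsilon(\alpha)$.*

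*Proof.* **The linear pattern.** Let $W\subseteq\mathbb Q[x,n]$ be the span of the $u_j^a$ with $0\le j\le k$ and $1\le a\le D$. Put $w=\dim W$ and $R=wD$. For $\theta=(\theta_1,\dots,\theta_w)\in(W^*)^w$, define
$$z_j(\theta)=\big(\theta_l(u_j^a)\big)_{l\in[w],\,a\in[D]}\in\mathbb Q^R .$$
The map $\theta\mapsto(z_0(\theta),\dots,z_k(\theta))$ is linear and injective. Let $\mathcal L$ be its image. This space depends only on the $P_j$, and it satisfies the hypotheses of Proposition 3.2:

- For $i\ne j$, the polynomials $u_i,u_j$ are algebraically independent. Their positive powers are therefore linearly independent, so $\theta\mapsto(z_i,z_j)$ is onto.
- Substituting a common root of the $P_j$ for $n$ gives a $\mathbb Q$-linear map $W\to\mathbb Q[x]$ with $u_j^a\mapsto x^a$. Composing it with functionals on $\mathbb Q[x]$ shows that $\mathcal L$ contains the diagonal.

Let $\Pi=\det(\theta_1,\dots,\theta_w)$, and call a point of $\mathcal L$ *nondegenerate* if $\Pi\ne0$ there. By Proposition 3.2, there is $L$ with $\log\log L\le\operatorname{qp}(1/\alpha)$ such that every subset of $[L]^R$ of density at least $\alpha/4$ contains a nondegenerate configuration.

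Let $\mathcal C$ be the set of nondegenerate configurations in $[L]^R$. For every $f:[L]^R\to[0,1]$,
$$\sum_{\mathbf z\in\mathcal C}\prod_jf(z_j)\ge(\alpha/4)^{k+1}\big(\mathbb Ef-\alpha/2\big).\tag{4}$$
Indeed, if the right side is positive, then $\{f\ge\alpha/4\}$ has density at least $\alpha/4$.

**Mapping the pattern into $G/\Gamma$.** We use one consequence of Theorem 2.2. If rational vectors $Y_1,\dots,Y_b$ generate the Lie algebra of a nilmanifold, then $\prod_\nu\exp(\sqrt2\,n_\nu Y_\nu)$, for $\mathbf n\in\mathbb Z^b$, is equidistributed in it. This is because a nonzero horizontal character takes a nonzero rational value on some $Y_\nu$.

Let $\zeta_\nu=\sum_{a=1}^D\zeta_{\nu,a}y^a$ be a rational basis of $\{\zeta\in\mathfrak k:\zeta(0)=0\}$. For integer parameters $\mathbf n=(n_{l\nu},n_\mu)$ and $z=(z_{l,a})\in[L]^R$, put
$$\Psi_{\mathbf n}(z)=\prod_{l,\nu}\exp\Big(\sqrt2\,n_{l\nu}\sum_az_{l,a}\zeta_{\nu,a}\Big)\prod_\mu\exp\big(\sqrt2\,n_\mu X_\mu\big)\,\Gamma ,$$
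with the products taken in a fixed order. For each $z$, this is equidistributed in $G/\Gamma$ as $\mathbf n$ varies.

Take $\mathbf z=\mathbf z(\theta)\in\mathcal C$, and regard $\zeta_\nu^u$ as an element of $\mathfrak g_{\mathbb Q}^{k+1}\otimes W$. Then
$$\big(\Psi_{\mathbf n}(z_j)\big)_j=\prod_{l,\nu}\exp\big(\sqrt2\,n_{l\nu}Y_{l\nu}\big)\prod_\mu\exp\big(\sqrt2\,n_\mu\Delta X_\mu\big)\,\Gamma^{k+1},
\qquad Y_{l\nu}=(\mathrm{id}\otimes\theta_l)\,\zeta_\nu^u .$$
The $\theta_l$ form a basis of $W^*$, so $Y_{1\nu},\dots,Y_{w\nu}$ span the same space as the coefficients of $\zeta_\nu^u$. Hence the $Y_{l\nu}$ and the $\Delta X_\mu$ generate exactly $\mathfrak h(\mathfrak k,u)$. The tuple is therefore equidistributed in $H/(H\cap\Gamma^{k+1})$.

Apply (4) to $F\circ\Psi_{\mathbf n}$ and average over $\mathbf n$. We get
$$|\mathcal C|\,I(F;\mathfrak k,u)\ge(\alpha/4)^{k+1}\alpha/2 .$$
Since $|\mathcal C|\le L^{R(k+1)}$, the proposition follows. ∎

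**Rescaled progressions.** We use auxiliary polynomials as in [Lu]. By compactness, the $P_j$ have a common root in $\widehat{\mathbb Z}$. Fix one, let $r_q\in[0,q)$ be its residue modulo $q$, and put
$$P_{j,q}(n)=P_j(r_q+qn)/q\in\mathbb Z[n],\qquad u(q)=\big(x+P_{j,q}(n)\big)_j .$$
The coefficients of $P_{j,q}$ are $O(q^d)$. Since $x+P_{j,q}(n)=u_j(qx,r_q+qn)/q$, we have
$$\mathfrak h(\mathfrak k,u(q))=\mathfrak h\big(\{\zeta(\cdot/q):\zeta\in\mathfrak k\},u\big).$$
So Proposition 4.1 holds for every $u(q)$, with the same $\varepsilon(\alpha)$.

## 5. Equidistribution or a drop in rank

A *model of size $(m,K)$* for $\psi:\mathbb Z\to[0,1]$ consists of:

- a representation $\psi(y)=F(e^{\xi(y)}\Gamma)$ as a nilsequence of degree $D$ and size $(m,K)$, with $0\le F\le1$;
- a Lie subalgebra $\mathfrak k\subseteq\operatorname{poly}(\mathfrak g)$ of height at most $K$ that contains $\xi$, contains all constants, and is invariant under the shifts $\zeta\mapsto\zeta(\cdot+t)$.

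The *rank* of the model is $\dim\mathfrak k$. It is at least $\dim G$.

For any integer $x_0$ and any positive integer $Q\le K^E$, the function $\psi(x_0+Q\,\cdot)$ has a model of size $(m,K^E)$ and the same rank. Its algebra is $\{\zeta(Q\,\cdot):\zeta\in\mathfrak k\}$.

Put $J=dD+1$.

**Lemma 5.1.** *Let $\psi$ have a model of size $(m,K)$. Let $q\le K$, let $L\ge K^E$ with $E$ sufficiently large, and put $M=\lfloor L^{1/2J}\rfloor$. Then one of the following holds.*

*(a) We have $|\mathbb E_{[L]}\psi-\int F|\le2/K$ and*
$$\Big|\mathbb E_{x\in[L],\,n\in[M]}\prod_j\psi(x+P_{j,q}(n))-I(F;\mathfrak k,u(q))\Big|\le2/K .$$

*(b) There is a positive integer $Q\le K^E$ with the following property. For every $x_0\in\mathbb Z$, some $\psi'$ with a model of size $(m,K^E)$ and smaller rank satisfies*
$$|\psi(x_0+Qy)-\psi'(y)|\le1/K\qquad(1\le y\le M^{1/2D}).$$

*Proof.* In this proof write $u$ for $u(q)$, and $\mathfrak h=\mathfrak h(\mathfrak k,u)$. This algebra has height at most $K^E$. For $x_1\in[L]$, consider the sequence
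$$n\mapsto\exp\xi^u(x_1+n^J,n).$$
It is polynomial in $H$ for the filtration $\mathfrak h_i=\mathfrak h\cap\mathfrak g_{\lceil i/J\rceil}^{k+1}$, which has degree $DJ$.

Test this sequence on $[M]$ against $F\otimes\dots\otimes F$ and $F\otimes1\otimes\dots\otimes1$. The second function has integral $\int F$, since $\mathfrak h\supseteq\Delta\mathfrak g$. Suppose that for every $x_1$ both averages are within $1/K$ of their integrals. Averaging over $x_1$ then gives (a), because $n^J\le L^{1/2}$.

Otherwise, Theorem 2.3 gives some $x_1$ and a nonzero horizontal character $\eta$ of $\mathfrak h$. Expand
$$\eta(\zeta^u(x,n))=\sum_{a\le D,\ b<J}\chi_{ab}(\zeta)\,x^an^b\qquad(\zeta\in\mathfrak k).\tag{5}$$
The map $\zeta\mapsto\zeta^u$ preserves brackets. So each $\chi_{ab}$ is a rational character of $\mathfrak k$, of height at most $K^E$. They do not all vanish, since $\eta$ is nonzero on some generator of $\mathfrak h$.

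The exponents $aJ+b$ are distinct. The conclusion of Theorem 2.3 therefore reads
$$\|\chi_{ab}(\xi(\cdot+x_1))\|_{\mathbb R/\mathbb Z}\le K^E/M\qquad\text{for }(a,b)\ne(0,0).\tag{6}$$

**Case 1: $\chi_{ab}\ne0$ for some $(a,b)\ne(0,0)$.** Choose such a character $\chi=\chi_{ab}$ with $a$ maximal. It vanishes on constants. Shifting $\zeta$ shifts $x$ in (5), so the maximality of $a$ makes $\chi$ invariant under shifts. By (6), there are $\ell\in\mathbb Z$ and $|\kappa|\le K^E/M$ such that
$$\chi(\xi(\cdot+x_0))=\ell+\kappa\qquad\text{for every }x_0 .$$

Choose a rational $\zeta\in\mathfrak k$ of height at most $K^E$ with $\chi(\zeta)=1$. After subtracting a constant, we may assume $\zeta(0)=0$. Then there is $Q\le K^E$ with $e^{\zeta(Qy)}\in\Gamma$ for all $y\in\mathbb Z$. Define $\xi'$ by
$$e^{\xi(x_0+y)}=e^{\kappa\zeta(y)}e^{\xi'(y)}e^{\ell\zeta(y)} .$$
It lies in $\ker\chi$, which is a proper shift-invariant subalgebra containing the constants. So $\psi'(y)=F(e^{\xi'(Qy)}\Gamma)$ has a model of the required size and rank. For $1\le y\le M^{1/2D}$, right invariance of the metric gives
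$$|\psi(x_0+Qy)-\psi'(y)|\le K\,d_G(e^{\kappa\zeta(Qy)},1)\le K^EM^{-1/2}\le1/K .$$

**Case 2: only $\chi_{00}$ is nonzero.** Substitute a common complex root of the $P_{j,q}$ for $n$ in (5). With $\eta_0=\eta\circ\Delta$, we obtain
$$\eta_0(\zeta(x))=\chi_{00}(\zeta)\qquad\text{for all }x\text{ and all }\zeta\in\mathfrak k .$$
Thus $\eta_0$ is a nonzero character of $\mathfrak g$. Put $\mathfrak g'=\ker\eta_0$. Then $\ker\chi_{00}$ is a shift-invariant subalgebra of $\operatorname{poly}(\mathfrak g')$ containing the constants $\mathfrak g'$.

Choose a Mal'cev basis vector $X$ with $\eta_0(X)\ne0$. Write $\chi_{00}(\xi)=(t+\ell)\eta_0(X)$, with $t\in[0,1)$ and $\ell\in\mathbb Z$. Then
$$e^\xi=e^{tX}e^{\xi'}e^{\ell X},\qquad \xi'\in\ker\chi_{00}.$$
Restrict $F(e^{tX}\,\cdot)$ to the nilmanifold of $\mathfrak g'$. This gives a model for $\psi$ itself, of size $(m,K^E)$ and smaller rank. So (b) holds with $Q=1$. ∎

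## 6. Proof of Theorem A

Call $f:\mathbb Z\to\{0,1\}$ *$q$-free* if $\prod_jf(x+P_{j,q}(n))=0$ for all $x\in\mathbb Z$ and $n\ge1$. We have
$$Q\,P_{j,qQ}(n)=P_{j,q}\big((r_{qQ}-r_q)/q+Qn\big),$$
and $(r_{qQ}-r_q)/q$ is a nonnegative integer. So if $f$ is $q$-free, then $f(x_0+Q\,\cdot)$ is $qQ$-free.

Suppose that $A$ is nonempty and contains no progression as in the theorem. Choose $q_0=O(1)$ so that the $P_j(n)$ are distinct for $n\ge q_0$. Restricting $1_A$ to a suitable residue class modulo $q_0$ gives a $q_0$-free function. It has mean $\delta\gg|A|/N$ on $[L_0]$, where $L_0=\lceil N/q_0\rceil$.

Let $\varepsilon=\varepsilon(\delta^2/8)$ be given by Proposition 4.1. Let $S=\operatorname{qp}(1/\varepsilon)$ be a sufficiently large integer, and put $m=3S^2$.

A *state* consists of a length $L$, a parameter $K\ge S^4$, a $q$-free function $f$ with $q\le K$, and a function $\psi$ with a model of size $(m,K)$. Its *energy* is
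$$\Phi=\mathbb E_{[L]}\big(f^2-(f-\psi)^2\big).$$
Note that $\Phi\le1$ and $\Phi\le2\,\mathbb E_{[L]}\psi$. We start with $L=L_0$, $q=q_0$, $K=S^4$ and $\psi\equiv\delta$. This state has rank $0$ and energy $\delta^2$.

**Claim.** *Suppose a state has $\Phi\ge\delta^2/2$, rank at most $2S^2$, and $L\ge K^E$ with $E$ sufficiently large. Then there is a state with $L'\ge L^c$ and $K'\le K^E$ for which one of the following holds.*

- *(A) $\Phi'\ge\Phi+1/S$, and the rank increases by at most $S$.*
- *(B) $\Phi'\ge\Phi-S^{-3}$, and the rank decreases.*

*Proof.* Given $Q$ and $L'$, a *window* is a progression $x_0+Q[L']\subseteq[L]$. For a bounded function, the average of its means over all windows differs from its mean on $[L]$ by $O(QL'/L)$. This error is at most $1/K$ in both cases below. Apply Lemma 5.1.

In case (b), take $L'=\lfloor M^{1/2D}\rfloor$ and choose a window of largest energy. Rescale it and replace $\psi$ by $\psi'$. The energy falls by $O(1/K)$, so (B) holds.

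In case (a), we have $\int F\ge\delta^2/4-2/K\ge\delta^2/8$. Proposition 4.1 gives $I(F;\mathfrak k,u(q))\ge\varepsilon$. Since $|P_{j,q}(n)|\le L^{1/2}$ on $[M]$, it follows that
$$\frac1L\sum_x\mathbb E_{n\in[M]}\prod_j(\psi1_{[L]})(x+P_{j,q}(n))\ge\varepsilon/2 .$$
The same expression with $f$ in place of $\psi$ is zero. Telescope, and apply Lemma 2.4 at the position occupied by $(f-\psi)1_{[L]}$. We get $Q\le K^C$ and $L'\asymp M^{1/2}$ such that
$$\|(f-\psi)(x_0+Q\,\cdot)\|_{U^{D+1}[L']}\ge\varepsilon^C$$
for a proportion at least $\varepsilon^C$ of the windows.

Rescale any such window to $[L']$, keeping the names $f$ and $\psi$. Theorem 2.1 gives a $1$-bounded nilsequence $\phi$ of degree $D$, on some $G^*/\Gamma^*$, with
$$\mathbb E(f-\psi)\phi\ge\rho=1/\operatorname{qp}(1/\varepsilon).$$
Put $\psi'=\max(0,\min(1,\psi+\rho\phi))$. Then
$$\mathbb E(f-\psi')^2\le\mathbb E(f-\psi-\rho\phi)^2\le\mathbb E(f-\psi)^2-\rho^2 .$$
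The function $\psi'$ has a model on $G\times G^*$. Its algebra is the direct sum of the rescaled $\mathfrak k$ and $\operatorname{poly}(\mathfrak g^*)$.

On the remaining windows, only rescale $\psi$. Some window now has energy at least $\Phi+\varepsilon^C\rho^2-1/K$. The bounds for $\rho$ and for the size of $\phi$ depend only on $\varepsilon$, not on $m$, $K$ or $q$. So we may choose $S$ at the outset so that $\varepsilon^C\rho^2\ge2/S$, $\dim\operatorname{poly}(\mathfrak g^*)\le S$, and $\phi$ has size $(S,S)$. Then (A) holds. ∎

Apply the claim repeatedly, stopping if $2S$ steps of type (A) have occurred. Throughout, the rank is at most $2S^2$ and there have been at most $2S^2$ steps of type (B). Hence $\Phi\ge\delta^2-2/S\ge\delta^2/2$ at every stage.

After $2S$ steps of type (A) the energy would exceed $1$. So the condition $L\ge K^E$ fails within $4S^2$ steps. This gives
$$c^{4S^2}\log L_0\le E^{4S^2+1}\log(S^4).$$
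As $E=\exp(m^C)$, we conclude that $\log\log N\le S^C\le\operatorname{qp}(1/\varepsilon)$. Taking two more logarithms,
$$\log\log\log\log N\ll\log\log(1/\varepsilon)\le\operatorname{qp}(2/\delta).$$
Therefore $\log_5N\le C(\log(2/\delta))^C$, which proves Theorem A. ∎

## 7. The degree of a relation

Notation now starts afresh, except for $u_j$, $\zeta^u$ and $\mathfrak h(\mathfrak k,u)$. The polynomials $P_j$ are those of §1.2. We set $\deg0=-\infty$ and $\mathbf 1=(1,\dots,1)$.

**Lemma 7.1.** *Let $V$ be the space of polynomials in $y_1,\dots,y_r$ with $\deg_{y_l}\le\tau_l$, and put $T=\sum\tau_l$. Let the numbers $c_j$ be distinct, and let the $a_j$ be positive integers with sum $a\le T+1$. Suppose that the $F_j\in V$ are not all zero, and that $F_j$ vanishes to order at least $T-a_j+1$ at $c_j\mathbf 1$. Then $\deg\sum F_j\ge T-a+1$.*

*Proof.* First let $r=1$. Then $F_j=\Lambda_j[(y-c)^T]$, where $\Lambda_j$ is a combination of derivatives in $c$, of order less than $a_j$, evaluated at $c_j$. If $\deg\sum F_j\le T-a$, then $\sum\Lambda_j$ kills $1,c,\dots,c^{a-1}$. Hermite interpolation forces every $\Lambda_j$ to vanish, a contradiction.

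In general, the operators
$$\partial=\sum_l\partial_l,\qquad 2\sum_ly_l\partial_l-T,\qquad\sum_l(\tau_ly_l-y_l^2\partial_l)$$
make $V$ an $\mathfrak{sl}_2$-module. Each irreducible summand can be identified with the polynomials in $t$ of degree at most $T-2\beta$, for some integer $\beta\ge0$. Under this identification $\partial$ becomes $d/dt$, and homogeneous degree $\nu$ becomes degree $\nu-\beta$. Translation by $c\mathbf 1$ is $e^{c\partial}$, so it becomes translation by $c$.

Choose a summand in which the components $f_j$ of the $F_j$ are not all zero. Each $f_j$ vanishes at $c_j$ to order at least $(T-2\beta)-(a_j-\beta)+1$. In particular $a_j>\beta$ if $f_j\ne0$. It suffices to show that $\deg\sum f_j\ge T-a+1-\beta$.

This is clear if only one $f_j$ is nonzero. Otherwise
$$\sum_{f_j\ne0}(a_j-\beta)\le a-2\beta\le T-2\beta+1,$$
and the case $r=1$ applies. ∎

**Proposition 7.2.** *Let $p_1,\dots,p_b$ be distinct polynomials that vanish at $0$ and have degree at most $e$, where $e\ge0$. Let $Q_1,\dots,Q_b\in\mathbb R[y_1,\dots,y_r]$ have maximal degree $d\ge b-1$. Then*
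$$G=\sum_iQ_i\big(y_1+p_i(n_1),\dots,y_r+p_i(n_r)\big)$$
*is nonzero. Moreover, for $w>e$, every monomial $y^\alpha n^\beta$ of $G$ that maximises the $w$-weight $w|\alpha|+|\beta|$ has $|\alpha|\ge d-b+1$.*

Taking $b=k+1$ gives Theorem B(1).

*Proof.* We induct on $b$. Subtracting $p_1$ from every $p_i$ does not change the terms of highest $w$-weight, so assume $p_1=0$. The case $b=1$ is then clear. For $b\ge2$ we may take $e=\max\deg p_i\ge1$.

It suffices to find one monomial of $G$ of highest $e$-weight with $|\alpha|\ge d-b+1$. Any monomial of highest $w$-weight then has at least this $y$-degree.

Group the $p_i$ by their coefficient $c_j$ of $n^e$. There are at least two groups. Let $b_j$ be the size of group $j$, and let $d_j$ be its largest $\deg Q_i$. Number the groups so that $d_1=d$. Form $G_j$ from group $j$ using the polynomials $p_i-c_jn^e$. Then
$$G=\sum_jG_j(y_1+c_jn_1^e,\dots,y_r+c_jn_r^e,n).$$
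By induction $G_1\ne0$, and the monomials of highest $e$-weight in each $G_j$ have $|\alpha|\ge d_j-b_j+1$. The last statement is trivial when $d_j<b_j-1$.

Give $y^\alpha n^\beta$ the multidegree $e\alpha+\beta$. The substitutions above preserve it. Among the multidegrees occurring in the $G_j$, choose $\kappa$ with $|\kappa|$ maximal. Let $F_j(y)$ be the $\kappa$-component of $G_j$, evaluated at $n=\mathbf 1$. It vanishes at $0$ to order at least $d_j-b_j+1$.

Put $T=\min\{d_j:F_j\ne0\}$. Monomials of $G_j$ have $e$-weight at most $ed_j$. Together with the statement about $G_1$, this gives
$$T\ge|\kappa|/e\ge d-b_1+1 .$$
Choose integers $\tau_l\ge\lfloor\kappa_l/e\rfloor$ with sum $T$. Put $a_1=b_1-d+T\ge1$, and $a_j=b_j$ for $j\ge2$. Then $a=b-d+T\le T+1$, and Lemma 7.1 gives
$$\deg\sum_jF_j(y+c_j\mathbf 1)\ge d-b+1 .$$
This sum is the $\kappa$-component of $G$ at $n=\mathbf 1$, so it supplies the required monomial. ∎

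**Proof of Theorem B(4).** Take the ten polynomials $0,n,2n,3n,4n$ and $n^{25}+b_\nu(n)$, where
$$(b_\nu)=(2n,\,-n^3,\,2n-n^3,\,2n^2,\,-2n^2).$$
Up to scaling, the only vector with $\sum a_\nu=\sum a_\nu b_\nu=0$ is $(a_\nu)=(-2,-2,2,1,1)$. Put $Q=y_1y_2(y_1-y_2)^2$. Direct calculation gives
$$\sum_\nu a_\nu\big(x_1+b_\nu(n_1)\big)\big(x_2+b_\nu(n_2)\big)=-4Q(n_1,n_2),$$
$$\sum_{j=0}^4(-1)^j\binom4jQ(x_1+jn_1,x_2+jn_2)=24Q(n_1,n_2).$$
Replace $x_l$ by $x_l+n_l^{25}$ in the first identity, and add six times the result to the second. This is a two-fold relation, so $s_0\ge4$.

Now consider a one-fold relation. By part (1), its degree is at most $8$. If we replace $n^{25}$ by a new variable $v$, the resulting polynomial has degree at most $24$ in $n$, so it still vanishes identically. Since $x$ and $x+v$ are independent variables, the relation splits as
$$\sum_jQ_j(x+jn)=-\mathcal E(n),\qquad\sum_\nu\widetilde Q_\nu(x+b_\nu(n))=\mathcal E(n).$$

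Consider any solution of the second equation, and let $e=\max\deg\widetilde Q_\nu$. If $e\ge2$, the coefficients of $x^e$ and $x^{e-1}$ show that the degree-$e$ coefficients are proportional to $(a_\nu)$. Also
$$\sum a_\nu(x+b_\nu)^2=0,\qquad\sum a_\nu(x+b_\nu)^3=12n^7-24n^5 .$$
So $e\le2$ implies $\deg\mathcal E\le3$, while $e=3$ implies $\deg\mathcal E=7$. The case $e\ge4$ is impossible, since differentiating in $x$ would give a solution with $e=3$ and $\mathcal E=0$.

In the first equation, the $Q_j'$ form a relation, so $\deg Q_j\le4$ by part (1). If some $Q_j$ had degree $4$, then $\deg\mathcal E=4$, because the five polynomials $(x+jn)^4$ are linearly independent. We have just excluded this. Hence every one-fold relation has degree at most $3$. ∎

## 8. Relations determine the characteristic factor

### Proof of Theorem B(2)

Put $s=\max(s_i,1)$. We first study a polynomial orbit $g(y)\Gamma$ with $g(0)=1$.

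**The limit distribution.** Write $g=e^\xi\gamma$, where $\log\gamma$ has rational coefficients and $\xi$ lies in a finite-dimensional rational subalgebra $\mathfrak k\subseteq y\,\mathfrak g[y]$. Choose this representation with $\dim\mathfrak k$ minimal.

Then $\chi(\xi)$ is irrational for every nonzero rational character $\chi$ of $\mathfrak k$. Otherwise we could choose a rational $\zeta\in\mathfrak k$ with $\chi(\zeta)=\chi(\xi)$, absorb $e^\zeta$ into $\gamma$, and pass to $\ker\chi$.

The sequence $\gamma(y)\Gamma$ is periodic [GT, Appendix A], say with period $q$. Let $\mathfrak h=\mathfrak h(\mathfrak k,u)$ and $H=\exp\mathfrak h$. On each coset of $q\mathbb Z^2$, the tuple $(g(u_j)\Gamma)_j$ is $e^{\xi^u(x,n)}$ applied to a fixed rational point.

Let $\eta$ be a nonzero rational character of $\mathfrak h$. As in (5), the coefficients of $\eta(\zeta^u)$ are rational characters of $\mathfrak k$, not all zero. The constant coefficient is zero, because $u_j(0,0)=0$. So $\eta(\xi^u)$ has an irrational nonconstant coefficient. By Theorem 2.2, applied on each coset, $(g(u_j)\Gamma)_j$ has an $H$-invariant limit distribution $\lambda$.

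**Invariance in the $i$th coordinate.** For $r\ge1$ and $\zeta_1,\dots,\zeta_r\in\mathfrak k$, put
$$B(y_1,\dots,y_r)=[\zeta_1(y_1),[\zeta_2(y_2),[\dots,\zeta_r(y_r)]]] .$$
Let $\mathfrak n_a$ be the span of all coefficients of total degree at least $a$ in all such $B$. By the Jacobi identity, this is a rational filtration of $\mathfrak n_1$. The polynomial $\xi$ is adapted to it.

For all $\mathbf t_1,\dots,\mathbf t_r\in\mathbb R^2$, we have
$$\big(B(u_j(\mathbf t_1),\dots,u_j(\mathbf t_r))\big)_j\in\mathfrak h .$$
So if $(\varphi_j)_j$ annihilates $\mathfrak h$, then $(\varphi_j\circ B)_j$ is an $r$-fold relation. Hence $\varphi_i$ kills $\mathfrak n_{s+1}$. It follows that $H$ contains $\exp\mathfrak n_{s+1}$ acting on the $i$th coordinate alone.

Let $F_j:G/\Gamma\to[-1,1]$ be continuous. The orbit $g(y)\Gamma$ lies in finitely many closed orbits of $\exp\mathfrak n_1$. On these, let $F^\flat$ be the average of $F_i$ over the orbits of $\exp\mathfrak n_{s+1}$. On each residue class modulo $q$, the sequence $\phi(y)=F^\flat(g(y)\Gamma)$ is a nilsequence of degree $s$, defined by a continuous function.

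By the invariance just proved, we may replace $F_i$ by $F^\flat$ when integrating against $\lambda$. The $i$th marginal $\nu$ of $\lambda$ is the limit distribution of $g(y)\Gamma$. Therefore
$$\Big|\int\bigotimes_jF_j\,d\lambda\Big|^2\le\int(F^\flat)^2d\nu=\int F_iF^\flat d\nu=\lim_N\mathbb E_{y\in[N]}F_i(g(y)\Gamma)\phi(y).\tag{7}$$

**Conclusion.** Let the $f_j$ be real and $1$-bounded, with $\mathbb E(f_i\mid Z_s)=0$. Some factor that is an inverse limit of nilsystems is characteristic [HK1, HK2, Le2]. So we may assume that the system is an ergodic nilsystem.

Approximate each $f_j$ within $\tau$ in $L^2$ by a continuous $1$-bounded $F_j$. For any point $\omega$, the standard embedding into a connected nilmanifold writes $F_j(T^y\omega)$ in the form studied above. For almost every $\omega$, the ergodic theorem gives
$$\int\bigotimes_jF_j\,d\lambda=\lim_N\mathbb E_{n\in[N]}\int\prod_jT^{P_j(n)}F_j\,d\mu .$$

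By the Wiener–Wintner theorem for nilsequences [EZ], for almost every $\omega$ the sequence $f_i(T^y\omega)$ has zero correlation with every nilsequence of degree $s$. As $s\ge1$, this includes $\phi$. So the right side of (7) is at most $\tau$. The limit for the $f_j$ therefore has modulus at most $\sqrt\tau+(k+1)\tau$. Let $\tau\to0$. ∎

### Proof of Theorem B(3)

Let $Q_j=\sum_\alpha c_{j,\alpha}y^\alpha$ be an $r$-fold relation with $\deg Q_i=s=s_i\ge1$. All degrees are less than $k$.

Let $U$ be a small cube about $0$ in $\mathbb T^{rk}$, with real coordinates $z_{l,a}$ for $l\in[r]$ and $0\le a<k$. On $U$, define
$$\Theta_j(z)=\sum_\alpha c_{j,\alpha}\prod_lz_{l,\alpha_l} .$$

Given integer polynomials $v_1,\dots,v_b$, let $\mathcal A$ be the additive group generated by the $v_\nu^a$ with $0\le a<k$. For $\theta\in\operatorname{Hom}(\mathcal A,\mathbb T)^r$, write $\theta[v]=(\theta_l(v^a))_{l,a}$.

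Suppose that $U$ is small enough and that every $\theta[v_\nu]$ lies in $U$. The relations among the generators of $\mathcal A$ are finitely generated. So the small real representatives define homomorphisms $\tilde\theta_l:\mathcal A\to\mathbb R$. For any signs and any indices $j_\nu$,
$$\sum_\nu\pm\Theta_{j_\nu}(\theta[v_\nu])=(\tilde\theta_1\otimes\dots\otimes\tilde\theta_r)\Big(\sum_\nu\pm Q_{j_\nu}\big(v_\nu(\mathbf t_1),\dots,v_\nu(\mathbf t_r)\big)\Big).\tag{8}$$
Fix $U$ so that this holds for the two lists $(u_j)_j$ and $(x+\omega\cdot\mathbf h)_{\omega\in\{0,1\}^s}$.

**The system.** Choose $\theta\in\operatorname{Hom}(\mathbb Z[x],\mathbb T)^r$ according to Haar measure, and choose $t$ uniformly in $[0,t_0]$. The process
$$W_j(n)=1_U(\theta[x+n])\exp\big(\sqrt{-1}\,t\,\Theta_j(\theta[x+n])\big)$$
is stationary. As $t_0\to\infty$, its law converges to a shift-invariant measure $\mu$. Writing $W^+=W$ and $W^-=\overline W$, the moments of $\mu$ are
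$$\int\prod_\nu W_{j_\nu}^{\pm}(n_\nu)\,d\mu=\mathbb P\Big(\text{all }\theta[x+n_\nu]\in U,\ \ \sum_\nu\pm\Theta_{j_\nu}(\theta[x+n_\nu])=0\Big).\tag{9}$$
Put $f_j=W_j(0)$.

**The polynomial average is positive.** By (8) and (9), $\int\prod_jT^{P_j(n)}f_j\,d\mu$ is the measure of a Bohr set of fixed rank and radius. It is bounded below by a positive constant independent of $n$.

**The function $f_i$ is uniform.** For the cube list with alternating signs and all $j_\nu=i$, the tensor in (8) is an $s$-fold difference of $Q_i$ in independent directions. It is nonzero. So the corresponding event in $\operatorname{Hom}(\mathcal A,\mathbb T)^r$ lies in a compact Haar-null set.

A nonzero element of $\mathcal A\subseteq\mathbb Z[x,\mathbf h]$ specialises to a nonzero polynomial in $x$ for a density-one set of $\mathbf h$. So for uniform $\mathbf h\in[N]^s$, the law of the induced element of $\operatorname{Hom}(\mathcal A,\mathbb T)^r$ tends to Haar measure. By (9), the $s$-dimensional cubic averages of $f_i$ tend to zero.

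On each ergodic component, these averages converge to the $2^s$th power of the Host–Kra seminorm [HK1]. Hence $\mathbb E(f_i\mid Z_{s-1})=0$ on almost every component.

**Total ergodicity.** Apply the same specialisation argument to lists made of polynomials $x+n_\nu$ and $x+h+n'_\nu$. The event in (9) is semialgebraic in a fundamental domain, so its boundary is null. Thus $\langle F,T^hF'\rangle$ converges as $h\to\infty$ for monomials $F,F'$ in the process. By density, it converges for all $F,F'\in L^2(\mu)$.

Every $T^q$-invariant function is therefore $T$-invariant, and almost every ergodic component is totally ergodic. The polynomial average has a nonzero limit on a set of components of positive measure. Almost any of these is the required system. ∎
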